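\documentclass[12pt]{amsart}
\title[Wandering domains of boundary actions]{Wandering domains for differentiable boundary actions of hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\Hy{{\mathbb H}}
\newcommand\Sph{{\mathbb S}}
\newcommand\eps{\varepsilon}
\newcommand\diam{\operatorname{diam}}
\newcommand\vol{\operatorname{vol}}
\newcommand\no{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
For every $n\geq1$ and $r<2$, every cocompact lattice of isometries of $\Hy^{n+1}$ has a $C^r$-action on $\Sph^n$ that is semi-conjugate and $C^0$-close to its boundary action and has a wandering domain. Hence the semi-conjugacy in the stability theorem of J.~Bowden and K.~Mann cannot be replaced by a conjugacy in any regularity below $C^2$. We also show that for $C^1$-actions the blown-up sets cannot have bounded geometry if $n\geq2$, and that almost no orbit can be blown up at all.
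\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}
\no
J.~Bowden and K.~Mann~\cite{BM22} proved that the action of the fundamental group of a closed negatively curved manifold on its sphere at infinity is topologically stable: every $C^0$-close action is semi-conjugate to it. They also gave examples, including a blow-up of an orbit, where the semi-conjugacy is not a conjugacy. These are actions by homeomorphisms. This leaves the question of whether the same can happen for actions by diffeomorphisms, or whether differentiability yields a Denjoy theorem for boundary actions.

We answer this question for hyperbolic lattices, in all dimensions and in every regularity below $C^2$. Throughout, $\Gamma$ is a cocompact lattice in the isometry group of $\Hy^{n+1}$, possibly with torsion. Denjoy-type actions and their gaps are defined in Section~\ref{S:Prelim}.

\begin{theorem}\label{T:Main}
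Let $n\geq1$, let $1<r<2$, and let $\xi\in\Sph^n$ be an endpoint of the axis of a loxodromic element of $\Gamma$. Arbitrarily $C^0$-close to the boundary action there is a Denjoy-type action $\rho$ of $\Gamma$ by $C^r$-diffeomorphisms of $\Sph^n$ that has a wandering domain. There is a gap over each point of $\Gamma\xi$, and all other fibers of the semi-conjugacy are points.

If the axis lies in a hyperbolic plane that is the fixed set of an element of $\Gamma$, then $\rho$ is not topologically conjugate to a $C^2$-action.
\end{theorem}

The hypothesis of the last assertion always holds for $n=1$, the element being the identity. In every dimension it holds for suitable axes in the lattice defined by the form $x_1^2+\dots+x_{n+1}^2-\sqrt2x_0^2$ over $\Z[\sqrt2]$, which contains the sign change of $x_3,\dots,x_{n+1}$.

The boundary action is known to be rigid under stronger assumptions. By a theorem of D.~Sullivan~\cite{Su85}, a $C^1$-\emph{close} action is topologically conjugate to it. On the circle, \'E.~Ghys~\cite{Gh87} proved that a $C^2$-action of a surface group with maximal Euler number is minimal. Thus $2$ is exactly the critical regularity when $n=1$. Actions of class $C^r$, $r<2$, that are topologically but not smoothly conjugate to a Fuchsian action arise from metrics of variable curvature, see~\cite{HK90}, but they are minimal. The topological stability theorem was extended to all hyperbolic groups with sphere boundary in~\cite{MM23}.

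The gaps in Theorem~\ref{T:Main} lie over special points, and for $n\geq2$ they become arbitrarily thin. The next two results show that restrictions of both kinds are forced by $C^1$ regularity.

\begin{theorem}\label{T:Geom}
If $n\geq2$, the gaps of a Denjoy-type $C^1$-action of $\Gamma$ do not have bounded geometry. In particular, they are not all round balls.
\end{theorem}

\begin{theorem}\label{T:Generic}
Let $n\geq1$, and suppose that the geodesic rays ending at $\xi\in\Sph^n$ are equidistributed in $\Gamma\backslash T^1\Hy^{n+1}$, as is the case for almost every $\xi$. Then no Denjoy-type $C^1$-action of $\Gamma$ has a gap over $\xi$.
\end{theorem}

To prove Theorem~\ref{T:Main} we apply the derived-from-Anosov construction of S.~Smale~\cite{Sm67} to the geodesic flow, and take the holonomy of the new stable foliation. The idea of obtaining Denjoy-type examples from such a holonomy is due to P.~D.~McSwiggen~\cite{McS93, McS95}, who used it on tori. We slow down all the unstable directions at nearly the same rate, gradually over many scales, and this gives every exponent below $2$. The regularity estimate is an explicit case of the invariant section method of~\cite{HPS77}.

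Theorem~\ref{T:Geom} is a counterpart of results on the shape of wandering domains of tori by A.~Norton and D.~Sullivan~\cite{NS96}, A.~Navas~\cite{Na17}, and S.~Merenkov~\cite{Me19}. From~\cite{Me19} we borrow the observation that, already in class $C^1$, the shapes of small wandering domains control the derivative on the minimal set. We combine it with a transboundary length--area argument in the sense of O.~Schramm~\cite{Sc95}.

\section{Preliminaries}\label{S:Prelim}

\subsection{Denjoy-type actions}\label{SS:Denjoy}
The M\"obius action of $\Gamma$ on $\Sph^n=\partial\Hy^{n+1}$ is called the \emph{boundary action}. All its orbits are dense. Two actions are $C^0$-\emph{close} if they are uniformly close on a fixed finite generating set. For $1<r<2$, the class $C^r$ consists of $C^1$-maps whose derivative is H\"older continuous with exponent $r-1$.

An action $\rho$ of $\Gamma$ by homeomorphisms of $\Sph^n$ is of \emph{Denjoy type} if there is a continuous surjection $h\colon\Sph^n\to\Sph^n$, called the \emph{semi-conjugacy}, such that

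\no
-- $h\circ\rho(\gamma)=\gamma\circ h$ for all $\gamma\in\Gamma$,

\no
-- all but countably many fibers $h^{-1}(\zeta)$ are single points,

\no
-- some fiber has non-empty interior.

\no
The interior of $h^{-1}(\zeta)$, if non-empty, is the \emph{gap over} $\zeta$. The action permutes the gaps, and we write $\Lambda$ for the complement of their union. The gaps have \emph{bounded geometry} if there is $c>0$ such that each gap $O$ contains a ball of radius $c\diam O$. A \emph{wandering domain} is a non-empty connected open set that is disjoint from its image under $\rho(\gamma)$ for every $\gamma\neq1$.

\begin{lemma}\label{L:Dense}
Every open ball $B$ centered at a point of $\Lambda$ contains a gap.
\end{lemma}
\begin{proof}
The map $h$ is not constant on $B$, so the connected set $h(B)$ is uncountable. It therefore contains a point $\zeta$ whose fiber is a single point. By compactness, the fibers over all points near $\zeta$ lie in $B$. The points that carry gaps form a non-empty invariant set, which is dense.
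\end{proof}

\subsection{The frame flow}\label{SS:Frame}
Let $G$ be the isometry group of $\Hy^{n+1}$. A choice of an orthonormal frame at a point $o$ identifies $G$ with the frame bundle, and $G/M$ with $T^1\Hy^{n+1}$, where $M={\rm O}(n)$. We write $g^+\in\Sph^n$ for the forward endpoint of the geodesic determined by $gM$. This identifies $T^1_o\Hy^{n+1}$ with $\Sph^n$.

We regard the Lie algebra $\mathfrak g$ as the space of left-invariant vector fields on $G$, or on the compact manifold $Q=\Gamma\backslash G$. It splits as
$$
\mathfrak g=\mathfrak s\oplus\mathfrak m\oplus\R X\oplus\mathfrak u,\qquad
\mathfrak s=\{S_v\colon v\in\R^n\},\quad \mathfrak u=\{U_v\colon v\in\R^n\}.
$$
Here $X$ generates the frame flow and commutes with $M$. The subalgebras $\mathfrak s$ and $\mathfrak u$ are abelian, $M$ acts on both through its standard representation, and
$$
[X,S_v]=S_v,\qquad [X,U_v]=-U_v,\qquad [S_v,U_w]\in\ell(v,w)X+\mathfrak m
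$$
for a bilinear form $\ell$. The level sets of $g\mapsto g^+$ are tangent to $\mathcal E_0=\mathfrak s\oplus\mathfrak m\oplus\R X$. In $T^1\Hy^{n+1}$ they are the weak stable leaves, and they are transverse to the unit tangent spheres. For each $g$, the map $u\mapsto(g\exp U_u)^+$ is a smooth embedding of $\R^n$ into $\Sph^n$.

\subsection{Two quoted results}\label{SS:Quoted}
The first is needed only for the last assertion of Theorem~\ref{T:Main}, and the second only for Theorem~\ref{T:Geom}.

\begin{theorem}\cite{Gh87}\label{T:Ghys}
Suppose that the fundamental group of a closed orientable surface of genus $k\geq2$ acts on the circle by orientation preserving $C^2$-diffeomorphisms and has a Cantor minimal set. Then the Euler number of the action is less than $2k-2$ in absolute value.
\end{theorem}

\begin{lemma}\cite{Bo88}\label{L:Boj}
Let $n\geq2$ and $R\geq1$. For any balls $B_i$ in $\Sph^n$ and any numbers $a_i\geq0$,
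$$
\Big\|\sum a_i\mathbf 1_{RB_i}\Big\|_{L^n}\leq C(n,R)\Big\|\sum a_i\mathbf 1_{B_i}\Big\|_{L^n},
$$
where $RB_i$ is the concentric ball with $R$ times the radius.
\end{lemma}

\section{Proof of Theorem~\ref{T:Main}}\label{S:Proof}
\no
We choose the base frame on the given axis and pointing to $\xi$. The stabilizer $\Gamma_\xi$ of $\xi$ is then a cocompact lattice in $M\exp(\R X)$, and the quotient $\Theta=\Gamma_\xi\backslash M\exp(\R X)$ is a compact submanifold of $Q$. Fix $b>0$ so small that
$$
(\theta,s,u)\mapsto\theta\exp S_s\exp U_u,\qquad \theta\in\Theta,\quad |s|,|u|\leq b,
$$
is an embedding. We call its image the \emph{box}. In these coordinates, $U_v$ is the derivative with respect to $u$ in the direction $v$. Along $X$ we have $\dot s=-s$ and $\dot u=u$. Right multiplication by $m\in M$ takes $(\theta,s,u)$ to $(\theta m,m^{-1}s,m^{-1}u)$.

Let $\eps=(2-r)/4$. Fix a smooth non-increasing function $\chi$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[b/2,\infty)$. Let $0<\delta<b/10$ be a small parameter. Since $\int_0^\delta dt/t=\infty$, there is a smooth non-increasing function $\kappa$ on $[0,\infty)$ such that
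$$
\kappa=1+\eps\ \text{ near }0,\qquad \kappa=0\ \text{ on }[\delta,\infty),\qquad |t\kappa'(t)|\leq\eps,
$$
and $\kappa$ takes the value $1$ at exactly one point $u_0$. Define $y\colon Q\to\R^n$ by
$$
y=-\chi(|s|)\kappa(|u|)\,u
$$
in the box, and by $y=0$ elsewhere. Then $|y|\leq2\delta$. The smooth vector field
$$
Y=X+U_y
$$
is invariant under the right action of $M$. We denote its flow by $f_t$, both on $Q$ and on $G$.

In the left trivialization of the tangent bundle, a vector $w$ transported by $Df_t$ satisfies $\dot w=[w,Y]+U_{dy(w)}$, where the bracket is that of $\mathfrak g$. Write
$$
w=S_\sigma+U_\tau+cY+\mu,\qquad \sigma,\tau\in\R^n,\quad c\in\R,\quad \mu\in\mathfrak m.
$$
The flow preserves $Y$ and each field in $\mathfrak m$, so the equation becomes
\begin{equation}\label{E:Var}
\dot\sigma=-\sigma,\qquad \dot\tau=A\tau+B\sigma,\qquad |\dot c|+|\dot\mu|\leq C|\sigma|,
\end{equation}
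where $A\tau=\tau+dy(U_\tau)$ and $B\sigma=dy(S_\sigma)-\ell(\sigma,y)y$.

Put $a=1-\chi(|s|)\kappa(|u|)$ in the box and $a=1$ elsewhere. In the box we have $A=aI-\chi\kappa'\,uu^T/|u|$. Hence $A$ is symmetric, and
\begin{equation}\label{E:A}
aI\leq A\leq(a+\eps)I,\qquad -\eps\leq a\leq1.
\end{equation}
The fields $S_\sigma$ are tangent to $\{u=0\}$, so their $u$-components are $O(|u||\sigma|)$. Moreover, $y$ does not depend on $\theta$, and $|\partial_uy|\leq2$, $|\partial_sy|=O(\delta)$. Therefore
\begin{equation}\label{E:B}
\|B\|\leq C_0\delta,
\end{equation}
with $C_0$ independent of $\delta$. The constants denoted by $C$ may depend on $\delta$.

Let $\Phi_t(g)$ be the solution of $\dot\Phi_t=A(f_tg)\Phi_t$ with $\Phi_0=I$, and set
$$
L_t(g)=e^{-t}\Phi_t(g)^{-1}B(f_tg),\qquad L=-\int_0^\infty L_t\,dt.
$$

\begin{lemma}\label{L:Reg}
The matrix function $L$ is of class $C^r$, and $\|L\|\leq2C_0\delta$.
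\end{lemma}
\begin{proof}
Fix $g\in Q$, and let $\lambda_t=\int_0^t(a(f_{t'}g)+\eps)\,dt'$. This function is non-decreasing, and $0\leq\lambda_t\leq(1+\eps)t$. By~\eqref{E:A}, for $0\leq t'\leq t$ we have
\begin{equation}\label{E:Phi}
\|\Phi_t\Phi_{t'}^{-1}\|\leq e^{\lambda_t-\lambda_{t'}},\qquad
\|\Phi_{t'}\Phi_t^{-1}\|\leq e^{-(\lambda_t-\lambda_{t'})+\eps(t-t')}.
\end{equation}
Together with~\eqref{E:B}, this gives $\|L_t\|\leq C_0\delta e^{-(1-\eps)t}$, and the bound for $L$ follows.

We now estimate derivatives with respect to $g$, taken along left-invariant fields. Let $W_t$ be the matrix of $Df_t$. By~\eqref{E:Var} and~\eqref{E:Phi},
$$
\|W_tW_{t'}^{-1}\|\leq Ce^{\lambda_t-\lambda_{t'}}.
$$
The matrix $W_t$ solves an equation $\dot W_t=(\mathcal A\circ f_t)W_t$ with $\mathcal A$ smooth on $Q$, so
$$
DW_t=\int_0^tW_tW_{t'}^{-1}\,D(\mathcal A\circ f_{t'})\,W_{t'}\,dt'.
$$
Hence $\|DW_t\|\leq Cte^{2\lambda_t}$. For a smooth function $F$ on $Q$ we obtain
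$$
\|D(F\circ f_t)\|\leq C_Fe^{\lambda_t},\qquad \|D^2(F\circ f_t)\|\leq C_F(1+t)e^{2\lambda_t}
$$
at the point $g$. Similarly,
$$
D(\Phi_t^{-1})=-\int_0^t\Phi_{t'}^{-1}\,D(A\circ f_{t'})\,\Phi_{t'}\Phi_t^{-1}\,dt'.
$$
A second differentiation gives one integral containing $D^2(A\circ f_{t'})$, and double integrals containing two first derivatives. In each integrand the factors involving $\Phi$ correspond to consecutive time intervals that fill $[0,t]$. By~\eqref{E:Phi}, the product of their norms is at most $e^{-\lambda_t+\eps t}$. The product rule now yields
$$
\|D^jL_t(g)\|\leq C(1+t)^2e^{-t+\eps t+(j-1)\lambda_t},\qquad j=0,1,2,
$$
with $C$ independent of $g$. Thus
$$
\|L_t\|_{C^1}\leq C(1+t)^2e^{-(1-\eps)t},\qquad \|L_t\|_{C^2}\leq C(1+t)^2e^{2\eps t}.
$$
By interpolation,
$$
\|L_t\|_{C^r}\leq C\|L_t\|_{C^1}^{2-r}\|L_t\|_{C^2}^{r-1}\leq C(1+t)^2e^{-(2-r-2\eps)t}.
$$
Since $2\eps<2-r$, the integral defining $L$ converges in $C^r$.
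\end{proof}

Let $\mathcal E$ be the $C^r$-distribution given by the equation $\tau=L\sigma$. It contains $Y$ and $\mathfrak m$, and it is invariant under $M$.

\begin{lemma}\label{L:Int}
The distribution $\mathcal E$ is invariant under $f_t$ and integrable. Moreover, $|Df_t(w)|\leq C|w|$ for all $w\in\mathcal E$ and $t\geq0$.
\end{lemma}
\begin{proof}
The solution of~\eqref{E:Var} satisfies $\sigma_t=e^{-t}\sigma_0$ and
$$
\tau_t=\Phi_t\Big(\tau_0+\int_0^tL_{t'}\sigma_0\,dt'\Big).
$$
It follows that
\begin{equation}\label{E:Quot}
\tau_t-L(f_tg)\sigma_t=\Phi_t(g)\big(\tau_0-L(g)\sigma_0\big).
\end{equation}
This proves invariance. For $w\in\mathcal E$, the components $\sigma_t$ and $\tau_t$ decay like $e^{-t}$, and $c_t,\mu_t$ stay bounded by~\eqref{E:Var}. This proves the last claim.

Since $\mathcal E$ is $C^1$, the bracket of vector fields defines a continuous, $f_t$-invariant tensor $\omega\colon\mathcal E\times\mathcal E\to TQ/\mathcal E$. It vanishes when one of its arguments lies in $\R Y+\mathfrak m$, because the flows of these fields preserve $\mathcal E$. Hence $|\omega(w,w')|\leq C|\sigma||\sigma'|$. By~\eqref{E:Quot}, the flow acts on $TQ/\mathcal E$ as $\Phi_t$. Therefore, for all $t\geq0$,
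$$
|\omega(w,w')|\leq C\|\Phi_t^{-1}\|e^{-2t}|\sigma||\sigma'|\leq Ce^{-(2-\eps)t}|\sigma||\sigma'|.
$$
Thus $\omega=0$, and the Frobenius theorem applies.
\end{proof}

We lift $\mathcal E$ to $G$ and project it to $T^1\Hy^{n+1}$. As $\delta\to0$, it converges uniformly to $\mathcal E_0$. For small $\delta$ it is therefore a $\Gamma$-invariant flat connection of class $C^r$ on the sphere bundle $T^1\Hy^{n+1}\to\Hy^{n+1}$. The fibers are compact and the base is simply connected, so every leaf meets every fiber exactly once. Let $p(g)\in\Sph^n$ be the point where the leaf through $gM$ meets $T^1_o\Hy^{n+1}$. We define the action $\rho$ by
$$
\rho(\gamma)p(g)=p(\gamma g).
$$
The map $\rho(\gamma)$ is the derivative of $\gamma$ at $o$, followed by parallel transport from $\gamma o$ to $o$. Parallel transport is given by an ordinary differential equation with $C^r$ coefficients, so $\rho(\gamma)$ is a $C^r$-diffeomorphism. As $\delta\to0$, continuous dependence of solutions gives $p(g)\to g^+$ uniformly on compact sets. In particular, $\rho(\gamma)\to\gamma$ uniformly for each $\gamma$.

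\begin{lemma}\label{L:Semi}
For small $\delta$ there is a continuous surjection $h\colon\Sph^n\to\Sph^n$ with $h\circ\rho(\gamma)=\gamma\circ h$. It tends to the identity as $\delta\to0$. If $\zeta\notin\Gamma\xi$, then $h^{-1}(\zeta)$ is a point.
\end{lemma}
\begin{proof}
Differentiation shows that
$$
f_t(g)=g\exp(U_{z_t(g)})\exp(tX),\qquad z_t(g)=\int_0^te^{-t'}y(f_{t'}g)\,dt'.
$$
The limit $z_\infty$ is continuous, and $|z_\infty|\leq2\delta$. The map $H(g)=g\exp U_{z_\infty(g)}$ commutes with $\Gamma$ and $M$, and it satisfies
$$
H(f_tg)=H(g)\exp(tX).
$$
So the forward orbit of $g$ stays at bounded distance from a geodesic ray ending at $H(g)^+$. By Lemma~\ref{L:Int}, the forward orbits of two points on one leaf stay at bounded distance from each other. Hence $H(g)^+$ is constant on leaves, and
$$
h(p(g))=H(g)^+
$$
defines a continuous equivariant map $h$. It is $O(\delta)$-close to the identity, and hence surjective.

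Suppose that $h^{-1}(\zeta)$ contains two points. Take a frame $g_0$ at $o$ with $g_0^+=\zeta$. On the unit ball of $\R^n$, the map $u\mapsto p(g_0\exp U_u)$ is uniformly close to the embedding $u\mapsto(g_0\exp U_u)^+$. By degree theory, its image contains a ball of fixed radius about $\zeta$. This ball contains $h^{-1}(\zeta)$ if $\delta$ is small, independently of $\zeta$. We thus find $g$ and $g'=g\exp U_d$, $d\neq0$, such that $H(g)^+=H(g')^+=\zeta$. Then $H(g)=H(g')$, and so for all $t$
$$
f_tg'=(f_tg)\exp U_{d_t},\qquad 0<|d_t|\leq4\delta.
$$

We now work in $Q$. If an orbit meets a point $(\theta_1,s_1,u_1)$ at which $a\leq0$, then it stays forever in the set $\{|s|\leq|s_1|,\ |u|\leq|u_1|\}$, because $a\leq0$ on this set and $\dot s=-s$, $\dot u=au$. Its lift then follows a translate of the axis in the positive direction. So if one of our two forward orbits meets $\{a\leq0\}$, then $\zeta\in\Gamma\xi$.

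Assume that neither does, and let $a_t,a_t'>0$ be the values of $a$ along them. We claim that
\begin{equation}\label{E:Sep}
\frac d{dt}|d_t|\geq\min(a_t,a_t')\,|d_t|.
\end{equation}
If neither point lies in the support of $y$, then $\dot d_t=d_t$ and the claim is clear. Otherwise both points lie in the box. They have the same coordinates $\theta,s$, and their last coordinates $u,u'$ have norm at most $5\delta$. If, say, $|u'|\geq|u|$, then $a_t'\geq a_t$, and
$$
\langle a_t'u'-a_tu,\,u'-u\rangle=a_t|u'-u|^2+(a_t'-a_t)\langle u',u'-u\rangle\geq a_t|u'-u|^2.
$$
This proves~\eqref{E:Sep}.

Since $d_t$ is bounded, the Lipschitz function $\min(a_t,a_t')$ is integrable on $[0,\infty)$, so it tends to $0$. Hence both orbits eventually stay in the part of the box where $|u|\leq5\delta$. Then $s\to0$, so eventually $\chi=1$ and $\dot u=(1-\kappa(|u|))u$. As $a>0$, we have $|u|>u_0$, and this equation makes $|u|$ grow beyond $5\delta$. This is a contradiction.
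\end{proof}

\begin{lemma}\label{L:Wand}
The point $\xi$ is an interior point of $h^{-1}(\xi)$, and this fiber contains a wandering domain.
\end{lemma}
\begin{proof}
Let $D=\{u\in\R^n\colon|u|<u_0\}$, and let $\psi_t$ be the flow of the radial field $(1-\kappa(|u|))u$ on $D$. This flow is complete, and all its orbits tend to $0$ as $t\to\infty$. For $u\in D$ we have
$$
f_t(\exp U_u)=\exp(tX)\exp U_{\psi_t(u)}.
$$
Hence the map $q(u)=p(\exp U_u)$ takes $D$ into $h^{-1}(\xi)$, and $q(0)=\xi$. It is a local diffeomorphism because $\mathfrak u$ is transverse to $\mathcal E$. This proves the first claim.

If $\gamma=m\exp(lX)\in\Gamma_\xi$, then $\gamma\exp U_u=\exp(lX)\exp(U_{mu})m$. Therefore
$$
\rho(\gamma)q(u)=q(\psi_{-l}(mu)).
$$
Taking $l$ very negative, we can move any two points of $D$ into a neighborhood of $0$ on which $q$ is injective. So $q$ is injective on $D$.

The action of $\Gamma_\xi$ on $D\setminus\{0\}$ given by the last formula is properly discontinuous. Its non-trivial elements with fixed points are finitely many non-trivial orthogonal maps. Hence some ball $D'\subset D$ is disjoint from its images under all non-trivial elements of $\Gamma_\xi$. The elements of $\Gamma\setminus\Gamma_\xi$ move $h^{-1}(\xi)$ off itself. Thus $q(D')$ is a wandering domain.
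\end{proof}

Lemmas~\ref{L:Semi} and~\ref{L:Wand} prove the first part of Theorem~\ref{T:Main}. Suppose now that the axis lies in a plane $\Pi$ that is the fixed set of $\iota\in\Gamma$. The element $\iota$ has finite order and fixes $o$. So $\rho(\iota)=\iota$, and the fixed set of this map is the circle $\partial\Pi$. The centralizer of $\iota$ in $\Gamma$ acts cocompactly on $\Pi$. By Selberg's lemma it has a subgroup $\Delta$ of finite index that acts freely on $\Pi$ and preserves its orientation.

The circle $\partial\Pi$ is invariant under $\rho(\Delta)$ and under $h$. The restriction of $h$ to it has degree one, since it is close to the identity. Consequently $\rho(\Delta)$ preserves the orientation of $\partial\Pi$, and $h$ induces a fiberwise degree one map between the flat circle bundles over $\Delta\backslash\Pi$ defined by $\rho$ and by the Fuchsian action. The Euler number of $\rho(\Delta)$ on $\partial\Pi$ is thus maximal in absolute value. This action has no finite orbit, since the Fuchsian action has none. It is not minimal, since $h$ collapses an arc about $\xi$. So it has a Cantor minimal set.

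If $\rho$ were conjugate to a $C^2$-action, the conjugacy would take $\partial\Pi$ to the fixed set of a $C^2$-diffeomorphism of finite order. Such a set is a $C^2$-submanifold, and the action of $\Delta$ on it would contradict Theorem~\ref{T:Ghys}.
\qed

\section{Proofs of Theorems~\ref{T:Geom} and~\ref{T:Generic}}\label{S:Obstr}
\no
In this section $\rho$ is an arbitrary Denjoy-type $C^1$-action with semi-conjugacy $h$, and $\vol$ is the normalized volume on $\Sph^n$. The following lemma is the bounded geometry version of~\cite[Lemma~3.1]{Me19}.

\begin{lemma}\label{L:Dil}
If the gaps have bounded geometry, then there is $C$ such that
$$
\|D_x\rho(\gamma)\|^n\leq C|\det D_x\rho(\gamma)|
$$
for all $x\in\Lambda$ and $\gamma\in\Gamma$.
\end{lemma}
\begin{proof}
Let $T=D_x\rho(\gamma)$, and let $l(T)$ be its least singular value. By Lemma~\ref{L:Dense} there are gaps $O_j$ that shrink to $x$. Put $r_j=\diam O_j$. Since the derivative is continuous, in normal coordinates $\rho(\gamma)$ differs on $O_j$ by $o(r_j)$ from an affine map with linear part $T$.

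The gap $\rho(\gamma)O_j$ therefore has diameter at least $2cr_j\|T\|-o(r_j)$, and it lies in a slab of width $r_jl(T)+o(r_j)$. It also contains a ball whose radius is $c$ times its diameter. Letting $j\to\infty$, we get $4c^2\|T\|\leq l(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Geom}]
Suppose that the gaps have bounded geometry. Let $O_1$ be the gap over a point $\xi$, and let $O_2$ be another gap. Choose $\gamma_k\in\Gamma$ so that $\gamma_ko$ tends to $\xi$ within bounded distance of a geodesic ray. After passing to a subsequence, there are points $\zeta_0\neq\zeta_1$ such that $\gamma_k^{-1}\xi\to\zeta_0$, while $\gamma_k^{-1}\zeta\to\zeta_1$ for all $\zeta\neq\xi$. Moreover, $\gamma_k\to\xi$ locally uniformly on $\Sph^n\setminus\{\zeta_1\}$. Put $g_k=\rho(\gamma_k)$.

Let $\phi\colon\Sph^n\to[0,1]$ be a smooth function that equals $0$ near $h^{-1}(\zeta_0)$ and $1$ near $h^{-1}(\zeta_1)$. Choose a closed interval $I\subset(0,1)$ of regular values. Set $\Sigma_t=\phi^{-1}(t)$ and $V=\phi^{-1}(I)$.

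For large $k$ we have $\phi=0$ on $g_k^{-1}O_1$ and $\phi=1$ on $g_k^{-1}O_2$. So $g_k\Sigma_t$ separates $O_1$ from $O_2$ for every $t\in I$. The number of components of $\Sigma_t$ does not depend on $t$. Since $n\geq2$, a bounded number of very small sets cannot separate two fixed balls. Hence there is $d>0$ such that, for all large $k$ and all $t\in I$, some component of $g_k\Sigma_t$ has diameter at least $d$.

On the other hand, the compact set $h(V)$ contains neither $\zeta_0$ nor $\zeta_1$. The sets $\gamma_kh(V)$ therefore shrink to $\xi$ and eventually omit $\xi$. Writing $V^*=h^{-1}(h(V))$, we conclude that
\begin{equation}\label{E:Vol}
\vol(g_kV^*)\to0.
\end{equation}

For a gap $O$, let $N(O)$ be its neighborhood of radius $\diam O$. Define
$$
\varrho_k=\|Dg_k\|\mathbf 1_\Lambda+\sum_{O\cap V\neq\emptyset}\frac{\diam g_kO}{\diam O}\mathbf 1_{N(O)}.
$$
The gaps are disjoint, and $N(O)$ lies in a fixed multiple of a ball contained in $O$. Lemmas~\ref{L:Boj} and~\ref{L:Dil}, and the bounded geometry of the gaps $g_kO$, give
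\begin{equation}\label{E:Mass}
\int_V\varrho_k^n\leq C\vol(g_kV)+C\sum_{O\cap V\neq\emptyset}(\diam g_kO)^n\leq C\vol(g_kV^*).
\end{equation}

Fix $d_1>0$ much smaller than the diameters of the components of all $\Sigma_t$. Let $\alpha$ be a piecewise smooth path in $V$ of diameter at least $d_1$, with endpoints $x,x'$. If $\alpha$ meets a gap $O$, then its length in $N(O)$ is at least $\min(d_1,\diam O)$. The function ${\rm dist}(g_kx,g_k(\cdot))$ maps $\alpha$ onto an interval. Estimating the length of this interval, we obtain
$$
{\rm dist}(g_kx,g_kx')\leq\int_{\alpha}\|Dg_k\|\mathbf 1_\Lambda+\sum_{O\cap\alpha\neq\emptyset}\diam g_kO\leq C\int_\alpha\varrho_k.
$$

Now let $x,x'$ lie in one component of $\Sigma_t$. Join both points by shortest paths in $\Sigma_t$ to a third point of this component, at distance at least $d_1$ from $x$, and average over the third point. Polar coordinates on the $(n-1)$-manifold $\Sigma_t$ give
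$$
{\rm dist}(g_kx,g_kx')\leq C\int_{\Sigma_t}\varrho_k\,\big({\rm dist}(x,\cdot)^{2-n}+{\rm dist}(x',\cdot)^{2-n}\big).
$$
Since $(n-2)n/(n-1)<n-1$, H\"older's inequality bounds the right-hand side by $C\|\varrho_k\|_{L^n(\Sigma_t)}$, with $C$ independent of $k$ and $t$. Thus $d^n\leq C\int_{\Sigma_t}\varrho_k^n$ for all $t\in I$ and all large $k$. Integration over $I$ contradicts~\eqref{E:Vol} and~\eqref{E:Mass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Generic}]
Choose a smooth compactly supported function $\vartheta\geq0$ on $\Hy^{n+1}$ whose translates under $\Gamma$ add up to $1$. For $z\in\Hy^{n+1}$, consider the probability measure
$$
\nu_z=\sum_{\gamma\in\Gamma}\vartheta(\gamma^{-1}z)\,\rho(\gamma)_*\vol=e^{w(z,\cdot)}\vol.
$$
For a unit tangent vector $v$ at $z$, let $\beta(v,x)$ be the derivative of $w(\cdot,x)$ along $v$. The function $\beta$ is continuous because $\rho$ is a $C^1$-action. It is invariant under $\Gamma$ because $\nu_{\gamma z}=\rho(\gamma)_*\nu_z$, and hence it is bounded. Writing $\angle_z$ for the visual angle at $z$, we set
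\begin{align*}
\beta_-(v)&=\min\{\beta(v,x)\colon h(x)=v^+\},\\
\beta_\eta(v)&=\max\{\beta(v,x)\colon \angle_z(h(x),v^+)\leq\eta\},\qquad \eta>0.
\end{align*}
The function $\beta_-$ is lower semicontinuous. As $\eta\to0$, we have $\beta_\eta(v)\to\beta_-(v)$ whenever $h^{-1}(v^+)$ is a point. This holds almost everywhere for the normalized Liouville measure $m$ on $\Gamma\backslash T^1\Hy^{n+1}$. We claim that
\begin{equation}\label{E:Exp}
\int\beta_-\,dm\geq n.
\end{equation}

Let $v_t$ be the orbit of $v$ under the geodesic flow, with base points $z_t$. Let $E_T=\{x\colon\angle_{z_T}(h(x),v^+)<1\}$. Since $h$ is continuous and onto, cocompactness gives $\nu_{z_T}(E_T)\geq c_0$ for a constant $c_0>0$. The set $h(E_T)$ lies in a ball of radius $C_ve^{-T}$ about $v^+$. For almost every $v$, the maximal function of the measure $h_*\vol$ is finite at $v^+$, and so $\nu_{z_0}(E_T)\leq C_ve^{-nT}$. Comparing the two bounds, we find $x\in E_T$ such that
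$$
nT-C_v\leq w(z_T,x)-w(z_0,x)=\int_0^T\beta(v_t,x)\,dt.
$$
For $0\leq t\leq T$ we have $\angle_{z_t}(h(x),v^+)\leq Ce^{t-T}$. The last integral is therefore at most $\int_0^T\beta_\eta(v_t)\,dt+C_\eta$. The ergodic theorem gives $\int\beta_\eta\,dm\geq n$, and~\eqref{E:Exp} follows as $\eta\to0$.

Now suppose that $v^+=\xi$ and that the orbit of $v$ is equidistributed. By lower semicontinuity and~\eqref{E:Exp}, the integral $\int_0^T\beta_-(v_t)\,dt$ tends to infinity with $T$. But
$$
1\geq\nu_{z_T}(h^{-1}(\xi))\geq\exp\Big(\int_0^T\beta_-(v_t)\,dt\Big)\,\nu_{z_0}(h^{-1}(\xi)).
$$
Hence $h^{-1}(\xi)$ has zero volume, and there is no gap over $\xi$.
\end{proof}

\section{Concluding remarks}
\no
For $n=1$, Theorems~\ref{T:Main} and~\ref{T:Ghys} together show that Denjoy-type deformations of a Fuchsian action exist in class $C^r$ precisely when $r<2$. For $n\geq2$ we have excluded $C^2$ regularity only for the examples in the last assertion of Theorem~\ref{T:Main}. We have not been able to settle the general case.

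\begin{conjecture}\label{C:C2}
If $n\geq2$, then $\Gamma$ has no Denjoy-type action on $\Sph^n$ by $C^2$-diffeomorphisms.
\end{conjecture}

By Theorem~\ref{T:Geom}, the gaps in a counterexample would have to degenerate, and the control of distortion on thin gaps is the main obstacle to a proof. The exponent $2$ enters our construction in Lemma~\ref{L:Reg}. Along orbits that avoid the box, expansion and contraction have the same rate, so our bound for the second derivative of $L_t$ does not decay.

Theorems~\ref{T:Main} and~\ref{T:Generic} treat two extreme cases, those of periodic and of equidistributed rays. Our gaps contain wandering domains, but each gap has an infinite, virtually cyclic stabilizer. It would be interesting to characterize the points of $\Sph^n$ that can carry a gap of a $C^r$-action, and to determine how this set depends on $r\in[1,2)$.

\begin{thebibliography}{McS95}

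\bibitem[Bo88]{Bo88} B.~Bojarski, \emph{Remarks on Sobolev imbedding inequalities}, Complex analysis, Joensuu 1987, Lecture Notes in Math. 1351, Springer, 1988, 52--68.

\bibitem[BM22]{BM22} J.~Bowden, K.~Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 55 (2022), 1003--1046.

\bibitem[Gh87]{Gh87} \'E.~Ghys, \emph{Classe d'Euler et minimal exceptionnel}, Topology 26 (1987), 93--105.

\bibitem[HPS77]{HPS77} M.~Hirsch, C.~Pugh, M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HK90]{HK90} S.~Hurder, A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. Inst. Hautes \'Etudes Sci. 72 (1990), 5--61.

\bibitem[MM23]{MM23} K.~Mann, J.~F.~Manning, \emph{Stability for hyperbolic groups acting on boundary spheres}, Forum Math. Sigma 11 (2023).

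\bibitem[McS93]{McS93} P.~D.~McSwiggen, \emph{Diffeomorphisms of the torus with wandering domains}, Proc. Amer. Math. Soc. 117 (1993), 1175--1186.

\bibitem[McS95]{McS95} P.~D.~McSwiggen, \emph{Diffeomorphisms of the $k$-torus with wandering domains}, Ergodic Theory Dynam. Systems 15 (1995), 1189--1205.

\bibitem[Me19]{Me19} S.~Merenkov, \emph{No round wandering domains for $C^1$-diffeomorphisms of tori}, Ergodic Theory Dynam. Systems 39 (2019), 3127--3135.

\bibitem[Na17]{Na17} A.~Navas, \emph{Wandering domains for diffeomorphisms of the $k$-torus: a remark on a question by Norton and Sullivan}, preprint, 2017.

\bibitem[NS96]{NS96} A.~Norton, D.~Sullivan, \emph{Wandering domains and invariant conformal structures for mappings of the $2$-torus}, Ann. Acad. Sci. Fenn. Math. 21 (1996), 51--68.

\bibitem[Sc95]{Sc95} O.~Schramm, \emph{Transboundary extremal length}, J. Anal. Math. 66 (1995), 307--329.

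\bibitem[Sm67]{Sm67} S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967), 747--817.

\bibitem[Su85]{Su85} D.~Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II: Structural stability implies hyperbolicity for Kleinian groups}, Acta Math. 155 (1985), 243--260.

\end{thebibliography}

\end{document}
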